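\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,mathtools,enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}
\setlist[enumerate,1]{label=(\roman*),ref=\roman*,leftmargin=*,itemsep=3pt}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{alphtheorem}{Theorem}
\renewcommand{\thealphtheorem}{\Alph{alphtheorem}}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{con}{Conventions}
\numberwithin{equation}{section}

\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Hom}{Hom}
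\DeclareMathOperator{\End}{End}

\title[Isogenies and the instability of $\CC(t)$]{Isogenies and the instability of $\CC(t)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{03C45 (03C60, 12L12, 14H52)}

\keywords{Stable fields conjecture, function field, strict order property, isotrivial genus one curve, isogeny}

\begin{document}

\begin{abstract}
We prove that the field $\CC(t)$ is unstable, by showing that the solubility of an explicit family of isotrivial genus one curves defines a preorder with infinite chains. More generally, the function field of a curve over an algebraically closed field of characteristic zero interprets the infinite binary tree, and is therefore neither simple nor rosy. We deduce that the Stable Fields Conjecture holds for all function fields.
\end{abstract}

\maketitle
\thispagestyle{empty}

\section{Introduction}\label{section:introduction}

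Johnson, Tran, Walsberg and Ye \cite{JTWY} proved that every large stable field is separably closed. (A field is \emph{large} if every smooth curve over it with one rational point has infinitely many.) Function fields are not large, and to our knowledge it was not known whether even the field $\CC(t)$ is stable. In this note we show that it is not.

A field $K$ is \emph{unstable} if there is a formula $\varphi(x,y)$ in the language of rings, possibly with parameters from $K$, such that for every $n$ there are tuples $a_1,\ldots,a_n$ and $b_1,\ldots,b_n$ from $K$ with
\[
  K\models\varphi(a_i,b_j)\quad\Longleftrightarrow\quad i\leq j.
\]
Otherwise $K$ is \emph{stable}; see \cite{Shelah,TZ} for background. Finite fields and separably closed fields are stable, and these are expected to be the only examples.

\begin{conjecture}[Stable Fields Conjecture]\label{conjecture:stable}
Every infinite stable field is separably closed.
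\end{conjecture}

Macintyre proved this for $\omega$-stable fields \cite{Macintyre}, and Cherlin and Shelah proved it for superstable fields \cite{CherlinShelah}. Duret treated pseudo-algebraically closed fields \cite{Duret}, and \cite{JTWY} extends this to all large fields.

Many function fields are known to be unstable. In positive characteristic one can use Artin--Schreier extensions \cite{KSW}. Complex function fields of transcendence degree at least two interpret arithmetic, by work of Kim--Roush and Eisentr\"ager \cite{KimRoush,Eisentraeger}, who detect valuations by means of conics. Such local obstructions are not available over $\CC(t)$, since by Tsen's theorem every conic over this field has a point and every norm map is surjective.

We replace conics by curves of genus one. Consider the equation
\begin{equation}\label{equation:main}
  V_{\lambda,\mu}\colon\quad
  (1-ty^2)(1-\mu ty^2)=(1-t)(1-\lambda t)\,z^2
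\end{equation}
in the unknowns $y$ and $z$, where $\lambda,\mu\neq0,1$ are constants. If $\lambda=\kappa^2$ and $\mu=4\kappa/(1+\kappa)^2$, then Gauss's quadratic transformation of elliptic integrals provides the solution
\begin{equation}\label{equation:gauss}
  y=\frac{1+\kappa}{1+\kappa t},\qquad
  z=\frac{1-\kappa t}{(1+\kappa t)^2}.
\end{equation}
Such solutions can be composed. The point of this paper is that in general they cannot be reversed: the curve $V_{\mu,\lambda}$ has no $\CC(t)$-point. Iterating Gauss's transformation thus produces an infinite sequence that is ordered by a formula. This settles the missing case of the following theorem.

\begin{alphtheorem}\label{theorem:A}
Every finitely generated transcendental extension of a field is unstable. In particular, the field $\CC(t)$ is unstable.
\end{alphtheorem}

For $\CC(t)$ we prove more than instability. A theory has the \emph{strict order property} if, in some model, a formula defines a preorder with an infinite strictly increasing chain. Such a theory is neither stable nor simple. The \emph{rosy} theories form a wider class, which contains both the simple and the o-minimal theories \cite{EO}. By the \emph{binary tree} we mean the set of finite words in two letters, ordered by the prefix relation.

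Define real algebraic numbers $\kappa_n,\lambda_n\in(0,1)$ by
\[
  \kappa_0=\frac12,\qquad
  \kappa_{n+1}=\frac{2\sqrt{\kappa_n}}{1+\kappa_n},\qquad
  \lambda_n=\kappa_n^2.
\]

\begin{alphtheorem}\label{theorem:B}
Let $k$ be an algebraically closed field containing $\overline{\QQ}$, and let $K$ be the function field of a curve over $k$. Choose $t\in K\setminus k$ such that $[K:k(t)]$ is odd. Then
\begin{enumerate}
\item the curve $V_{\lambda_i,\lambda_j}$ has a $K$-point if and only if $i\leq j$;
\item the field $K$ interprets the binary tree without parameters.
\end{enumerate}
Moreover, the theory of $K$ has the strict order property and is not rosy.
\end{alphtheorem}

An element $t$ as in the theorem always exists: by Riemann--Roch, there is a function with a single pole of large odd order. Note that the unstable formula in~(i) is existential and consists of one equation.

The proof of Theorem~\ref{theorem:B} rests on a description of the pairs $(\lambda,\mu)$ for which \eqref{equation:main} is soluble. Let $E_\lambda$ be the elliptic curve $w^2=x(1-x)(1-\lambda x)$, and let $T_\lambda=(0,0)$, a point of order two. We show that $V_{\lambda,\mu}$ has a $K$-point exactly when some homomorphism $E_\mu\to E_\lambda$ sends $T_\mu$ to $T_\lambda$. Being isogenous is a symmetric relation, but this pointed version is not. It records the direction in which one travels through the tree of $2$-power isogenies.

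Several ingredients are classical. The link between rational solutions of equations such as \eqref{equation:main} and isogenies goes back to Jacobi's transformation theory \cite{Jacobi}, and the tree in question is the tree of lattices of \cite[Chapter~II]{Serre}. The use of twisted elliptic curves to define groups of homomorphisms in rational function fields is due to Denef \cite{Denef}, building on a construction of Manin. It is a known consequence that the isogeny relation and the set of singular moduli are definable in $\CC(t)$. These sets were studied by Scanlon \cite{Scanlon}, who showed that the field $\CC$ with a predicate for the singular moduli is stable and decidable. What we add is the observation that the action of isogenies on $2$-torsion is also definable, and that it carries an order. Our results do not determine whether the theory of $\CC(t)$ is decidable, or whether it has the independence property.

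\begin{con}
Fields are regarded as structures in the language of rings. Curves are geometrically integral. Throughout, $k$ is an algebraically closed field of characteristic zero with a fixed embedding $\overline{\QQ}\subset k$.
\end{con}

\section{Families of genus one curves}\label{section:curves}

For $\lambda\in k\setminus\{0,1\}$, put $q_\lambda(x)=(1-x)(1-\lambda x)$. Thus $V_{\lambda,\mu}$ is the affine curve over $k(t)$ given by
\[
  q_\mu(ty^2)=q_\lambda(t)z^2.
\]
We begin with two standard facts. The first reduces the study of this equation to the rational function field.

\begin{lemma}\label{lemma:odd}
Let $K$ be a finite extension of $k(t)$ of odd degree.
\begin{enumerate}
\item For $\lambda,\mu\in k\setminus\{0,1\}$, the curve $V_{\lambda,\mu}$ has a $K$-point if and only if it has a $k(t)$-point.
\item The subfield $k$ is definable in $K$ without parameters.
\end{enumerate}
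\end{lemma}

\begin{proof}
The polynomial $q_\mu(ty^2)$ is separable of degree four in $y$. Hence $V_{\lambda,\mu}$ is smooth, and its smooth projective model $C$ has genus one. The polar divisor of $y$ on $C$ has degree two. It is a single closed point, with residue field $k(t)(\sqrt{q_\lambda(t)})$, because $q_\lambda(t)$ is not a square in $k(t)$.

A $K$-point of $C$ gives a closed point of odd degree. Then $C$ has a divisor of degree one, and hence a $k(t)$-point by Riemann--Roch. This point is not a pole of $y$, so it lies on $V_{\lambda,\mu}$. The converse is clear. This proves~(i).

Let $g$ be the genus of $K$. The curve $v^2=1+u^{2g+3}$ has genus $g+1$, so all of its $K$-points are constant by Riemann--Hurwitz. Thus the formula $\exists v\,(v^2=1+u^{2g+3})$ defines $k$.
\end{proof}

\subsection{Pointed isogenies}\label{subsection:isogenies}

Recall that $E_\lambda$ is the elliptic curve $w^2=xq_\lambda(x)$ over $k$, with origin $O$ at infinity, and that $T_\lambda=(0,0)$. Put $N_\lambda=\{O,T_\lambda\}$. The function $x$ has divisor $2(T_\lambda)-2(O)$. By Legendre's normal form, every pair consisting of an elliptic curve over $k$ and a point of order two is isomorphic to some $(E_\lambda,T_\lambda)$.

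We call a homomorphism $\alpha\colon E_\mu\to E_\lambda$ \emph{pointed} if $\alpha(T_\mu)=T_\lambda$, and we write $\mu\preceq\lambda$ if such a homomorphism exists. A pointed homomorphism is nonzero, hence an isogeny. Since pointed homomorphisms can be composed, $\preceq$ is a preorder on $k\setminus\{0,1\}$. We use the basic properties of isogenies in \cite[Chapter~III]{Silverman}. In particular, isogenies over $k$ are \'etale, and a homomorphism that kills the kernel of an isogeny factors through it.

\begin{proposition}\label{proposition:criterion}
Let $\lambda,\mu\in k\setminus\{0,1\}$. Then
\[
  V_{\lambda,\mu}\bigl(k(t)\bigr)\neq\emptyset
  \quad\Longleftrightarrow\quad \mu\preceq\lambda.
\]
More precisely, a point $(y,z)\in V_{\lambda,\mu}(k(t))$ gives a pointed homomorphism $E_\mu\to E_\lambda$ whose degree is the degree of the rational function $ty^2$.
\end{proposition}

\begin{proof}
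Identify $t$ with the $x$-coordinate on $E_\lambda$, so that $k(E_\lambda)=k(t,w)$ with $w^2=tq_\lambda(t)$. The nonconstant morphisms $\psi\colon E_\lambda\to E_\mu$ that commute with $[-1]$ are exactly the maps
\[
  \psi(t,w)=\bigl(X(t),\,wW(t)\bigr),
\]
where $X,W\in k(t)$, the function $X$ is nonconstant, and
\begin{equation}\label{equation:twist}
  Xq_\mu(X)=tq_\lambda(t)W^2.
\end{equation}
Both $x$-coordinates have degree two, so $\deg\psi=\deg X$.

We determine the class of $X$ modulo squares. Let $P\in E_\lambda(k)$ lie over $c\in\PP^1(k)$, and let $e_P$ be the ramification index of $t$ at $P$. Thus $e_P=2$ if $P\in E_\lambda[2]$, and $e_P=1$ otherwise. Since $\psi$ is a translate of an isogeny, it is \'etale. Therefore
\[
  e_P\ord_c(X)=\ord_{\psi(P)}(x)=
  \begin{cases}
    \pm2 & \text{if }\psi(P)\in N_\mu,\\
    0 & \text{otherwise}.
  \end{cases}
\]
Hence $\ord_c(X)$ is odd if and only if $P\in E_\lambda[2]\cap\psi^{-1}(N_\mu)$. As $k$ is algebraically closed, $X/t$ is a square in $k(t)$ if and only if $X$ has odd order at $0$ and $\infty$ and nowhere else. The points of $E_\lambda$ over $0$ and $\infty$ are $T_\lambda$ and $O$. We obtain
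\begin{equation}\label{equation:square}
  X/t\text{ is a square in }k(t)
  \quad\Longleftrightarrow\quad
  E_\lambda[2]\cap\psi^{-1}(N_\mu)=N_\lambda.
\end{equation}

Next, let $\phi\colon E_\lambda\to E_\mu$ be an isogeny with dual $\widehat\phi$. The Weil pairing on $2$-torsion satisfies
\[
  \langle\phi(P),T_\mu\rangle=\langle P,\widehat\phi(T_\mu)\rangle
  \qquad\text{for }P\in E_\lambda[2];
\]
see \cite[Proposition~III.8.2]{Silverman}. The orthogonal complement of a point $T$ of order two is $\{O,T\}$. It follows that $E_\lambda[2]\cap\phi^{-1}(N_\mu)$ is the orthogonal complement of $\widehat\phi(T_\mu)$, and thus
\begin{equation}\label{equation:dual}
  E_\lambda[2]\cap\phi^{-1}(N_\mu)=N_\lambda
  \quad\Longleftrightarrow\quad
  \widehat\phi(T_\mu)=T_\lambda.
\end{equation}

Now let $(y,z)\in V_{\lambda,\mu}(k(t))$. Then $y\neq0$, since $q_\lambda(t)$ is not a square. The function $X=ty^2$ has odd order at $0$, so it is nonconstant. Together with $W=yz$ it satisfies \eqref{equation:twist}, and hence defines a morphism $\psi$. By \eqref{equation:square}, we have $E_\lambda[2]\cap\psi^{-1}(N_\mu)=N_\lambda$. In particular $\psi(O)\in N_\mu$, so the isogeny $\phi=\psi-\psi(O)$ satisfies $\phi^{-1}(N_\mu)=\psi^{-1}(N_\mu)$. By \eqref{equation:dual}, its dual $\widehat\phi$ is pointed. It has degree $\deg\phi=\deg X$.

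Conversely, let $\alpha\colon E_\mu\to E_\lambda$ be pointed, and write $\widehat\alpha=(X,wW)$. By \eqref{equation:dual} and \eqref{equation:square}, we have $X=ty^2$ for some $y\in k(t)^\times$. Then \eqref{equation:twist} shows that $(y,W/y)$ is a point of $V_{\lambda,\mu}$.
\end{proof}

\begin{remark}
The curve $V_{\lambda,\mu}$ has a point over every completion of $k(t)/k$. Away from $t=1$ and $t=1/\lambda$, the function $q_\lambda(t)$ is locally a square, and one can take $y=0$. At these two places $t$ is locally a square, and one can take $y=t^{-1/2}$ and $z=0$. Thus the associated genus one fibration has no multiple fibres, and the obstruction in Proposition~\ref{proposition:criterion} is global.
\end{remark}

We now describe the preorder $\preceq$ above a curve without complex multiplication.

\begin{proposition}\label{proposition:tree}
Suppose that $\End(E_\mu)=\ZZ$, and let $\Lambda=\{\lambda\in k\setminus\{0,1\}:\mu\preceq\lambda\}$. Then the partially ordered set associated with $(\Lambda,\preceq)$ is isomorphic to the binary tree.
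\end{proposition}

\begin{proof}
Let $\mathcal T$ be the set of cyclic subgroups of $E_\mu(k)$ of $2$-power order that do not contain $T_\mu$, ordered by inclusion. It contains the trivial subgroup and exactly two subgroups of order two. For $n\geq1$, a cyclic subgroup of order $2^n$ lies in exactly two cyclic subgroups of order $2^{n+1}$, and all three have the same element of order two. Since the subgroups of a cyclic $2$-group form a chain, $\mathcal T$ is isomorphic to the binary tree.

Let $\lambda\in\Lambda$. Composition with an isogeny $E_\lambda\to E_\mu$ embeds $\Hom(E_\mu,E_\lambda)$ into $\End(E_\mu)=\ZZ$. Thus this group is infinite cyclic, and its two generators are precisely its elements with finite cyclic kernel. Let $\alpha_\lambda$ be a generator. Some multiple $m\alpha_\lambda$ is pointed. Since even multiples kill $T_\mu$, the integer $m$ is odd, and so $\alpha_\lambda$ itself is pointed. Hence the $2$-primary part $H_\lambda$ of $\ker\alpha_\lambda$ belongs to $\mathcal T$.

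Every $H\in\mathcal T$ arises in this way. Indeed, choose $\lambda$ such that $(E_\lambda,T_\lambda)$ is isomorphic to $E_\mu/H$ together with the image of $T_\mu$. The quotient map is pointed and has cyclic kernel, so $\lambda\in\Lambda$ and $H_\lambda=H$.

It remains to show, for $\lambda,\nu\in\Lambda$, that
\[
  \lambda\preceq\nu\quad\Longleftrightarrow\quad H_\lambda\subseteq H_\nu.
\]
If $\beta\colon E_\lambda\to E_\nu$ is pointed, then so is $\beta\alpha_\lambda$. Thus $\beta\alpha_\lambda=m\alpha_\nu$ with $m$ odd. The $2$-group $H_\lambda$ is killed by $m\alpha_\nu$, and hence by $\alpha_\nu$. Conversely, suppose that $H_\lambda\subseteq H_\nu$, and let $m$ be the odd part of $\deg\alpha_\lambda$. Then $m\alpha_\nu$ kills $\ker\alpha_\lambda$, so $m\alpha_\nu=\beta\alpha_\lambda$ for some homomorphism $\beta\colon E_\lambda\to E_\nu$. Evaluating at $T_\mu$ gives $\beta(T_\lambda)=mT_\nu=T_\nu$.
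\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:B}]
By Lemma~\ref{lemma:odd}(i) and Proposition~\ref{proposition:criterion}, for all $\lambda,\mu\in k\setminus\{0,1\}$ we have
\begin{equation}\label{equation:criterion_K}
  V_{\lambda,\mu}(K)\neq\emptyset
  \quad\Longleftrightarrow\quad \mu\preceq\lambda.
\end{equation}
The curve $E_\lambda$ has $j$-invariant $256(\lambda^2-\lambda+1)^3/(\lambda^2(\lambda-1)^2)$. For $\lambda=\lambda_0=1/4$ this equals $2^4\cdot13^3/9$, which is not an algebraic integer. Therefore $\End(E_{\lambda_0})=\ZZ$ by \cite[Theorem~II.6.1]{SilvermanAdvanced}, and the same holds for every curve isogenous to $E_{\lambda_0}$.

Fix $n\geq0$, and put $\kappa=\kappa_n$ and $X=(1+\kappa)^2t/(1+\kappa t)^2$. Since $\lambda_{n+1}=4\kappa/(1+\kappa)^2$, we have
\[
  1-X=\frac{(1-t)(1-\lambda_nt)}{(1+\kappa t)^2},
  \qquad
  1-\lambda_{n+1}X=\frac{(1-\kappa t)^2}{(1+\kappa t)^2}.
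\]
Thus \eqref{equation:gauss} is a point of $V_{\lambda_n,\lambda_{n+1}}$, and $ty^2=X$ has degree two. By Proposition~\ref{proposition:criterion}, there is a pointed homomorphism $E_{\lambda_{n+1}}\to E_{\lambda_n}$ of degree two. Composing these maps gives, for $i\leq j$, a pointed homomorphism $E_{\lambda_j}\to E_{\lambda_i}$ of degree $2^{j-i}$. Hence $V_{\lambda_i,\lambda_j}(K)\neq\emptyset$ for $i\leq j$.

Suppose that $i>j$ and that $V_{\lambda_i,\lambda_j}(K)\neq\emptyset$. By \eqref{equation:criterion_K}, there is a pointed homomorphism $E_{\lambda_j}\to E_{\lambda_i}$. Compose it with the pointed homomorphism $E_{\lambda_i}\to E_{\lambda_j}$ of degree $2^{i-j}$. The result is an endomorphism of $E_{\lambda_j}$ of even degree that fixes $T_{\lambda_j}$. But an endomorphism of even degree is multiplication by an even integer, and so kills $T_{\lambda_j}$. This contradiction proves~(i).

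For $\lambda,\mu\in k\setminus\{0,1\}$, we claim that
\begin{equation}\label{equation:definition}
  \mu\preceq\lambda
  \quad\Longleftrightarrow\quad
  \forall\tau\in K\setminus k\ \ \exists y,z\in K\colon\
  q_\mu(\tau y^2)=q_\lambda(\tau)z^2.
\end{equation}
The forward implication is Proposition~\ref{proposition:criterion} for the subfield $k(\tau)$. The converse follows from \eqref{equation:criterion_K} on taking $\tau=t$. By \eqref{equation:definition} and Lemma~\ref{lemma:odd}(ii), the preorder $\preceq$ is definable in $K$ without parameters, and hence so is the set $\Lambda=\{\lambda:1/4\preceq\lambda\}$. Proposition~\ref{proposition:tree} now gives~(ii). Since the binary tree has infinite increasing chains, the theory of $K$ has the strict order property.

To show that this theory is not rosy, we use the equivalence relation ranks of Ealy and Onshuus. Work in a sufficiently saturated elementary extension, and let $(\sim_c)_c$ be a definable family of equivalence relations. A definable set has rank at least $0$ if it is nonempty. It has rank at least $n+1$ if, for some $c$, it meets infinitely many $\sim_c$-classes in sets of rank at least $n$. In a rosy theory, all such ranks are finite, also on imaginary sorts \cite{EO}.

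In the interpreted tree, let $a\wedge c$ denote the greatest common lower bound of $a$ and $c$, and put $a\sim_cb$ if $a\wedge c=b\wedge c$. The \emph{cone} above a vertex $v$ is the set of all $a\succeq v$. We show by induction that every cone has rank at least $n$, the case $n=0$ being clear. Given $v$, saturation provides $c\succeq v$ such that there are infinitely many $u$ with $v\preceq u\prec c$. Each such $u$ has an immediate successor $u'$ that is not below $c$. The cone above $u'$ lies in the cone above $v$, and all its elements $a$ satisfy $a\wedge c=u$. These cones therefore lie in distinct $\sim_c$-classes, and they have rank at least $n$ by induction. Thus the cone above $v$ has rank at least $n+1$. The rank is therefore infinite, and the theory of $K$ is not rosy.
\end{proof}

\subsection{Other fields of constants}\label{subsection:constants}

When the constant field has enough finite extensions, norms detect valuations. This device is familiar from the definability theory of global fields; see \cite{Rumely}. We include the short form of it that we need.

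\begin{lemma}\label{lemma:norms}
Let $K$ be a field and let $\ell$ be a prime. Suppose that $K$ has infinitely many inequivalent discrete valuations whose residue fields have characteristic zero and contain an element that is not an $\ell$-th power. Then $K$ is unstable.
\end{lemma}

\begin{proof}
Let $\varphi(a,b)$ be the formula saying that $b$ is a norm from the $K$-algebra $K[u]/(u^\ell-a)$. Choose $n$ normalized valuations $v_1,\ldots,v_n$ as in the statement, with completions $K_1,\ldots,K_n$. By weak approximation, there are $a_1,\ldots,a_n\in K^\times$ such that
\[
  v_j(a_i-1)>0\quad\text{if }i\leq j,
  \qquad
  v_j(a_i)=1\quad\text{if }i>j.
\]
Let $A_j$ be the tensor product of the \'etale algebras $K[u]/(u^\ell-a_i)$ with $i\leq j$. By Hensel's lemma, $A_j\otimes_KK_j$ has $K_j$ as a direct factor, so its norm map to $K_j$ is surjective. Since $A_j$ is dense in $A_j\otimes_KK_j$, some norm $b_j\in K$ from $A_j$ is a $v_j$-unit whose residue is not an $\ell$-th power.

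If $i\leq j$, then $\varphi(a_i,b_j)$ holds by transitivity of norms. If $i>j$, then $K_j[u]/(u^\ell-a_i)$ is a totally ramified field extension of degree $\ell$. Every unit that is a norm from this extension has an $\ell$-th power as its residue, so $\varphi(a_i,b_j)$ fails.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:A}]
Let $K$ be a finitely generated transcendental extension of a field. Suppose first that $K$ has characteristic $p>0$. It carries a discrete valuation, and an element of valuation $-1$ is not of the form $u^p-u$. Since an infinite stable field has no Artin--Schreier extensions \cite{KSW}, the field $K$ is unstable.

Now suppose that $K$ has characteristic zero. Then $K$ is the function field of a smooth projective curve $C$ over some subfield $F$. A finite extension of $K$ is interpretable in $K$, and is thus stable if $K$ is. We may therefore replace $F$ by any finite extension. If some finite extension of $F$ is algebraically closed, then Theorem~\ref{theorem:B}(i) shows that $K$ is unstable.

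Otherwise, we first enlarge $F$ so that $C$ has a rational point. The field $F$ still has a nontrivial finite Galois extension. Replace $F$ by the fixed field of an element of prime order $\ell$ in the Galois group, and adjoin the $\ell$-th roots of unity. By Kummer theory, some $a\in F$ is then not an $\ell$-th power. Taking norms shows that $a$ is not an $\ell$-th power in any extension of $F$ of degree prime to $\ell$. A divisor of degree one on $C$ can be moved away from any finite set, so $C$ has infinitely many closed points of degree prime to $\ell$. Their valuations satisfy the hypothesis of Lemma~\ref{lemma:norms}, and hence $K$ is unstable.
\end{proof}

\end{document}
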